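\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[thm]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\un}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cross}{Cross}
\DeclareMathOperator{\Circ}{Circ}
\title{Quasi-independence for nodal lines beyond the Harris threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that crossing events of a smooth stationary planar Gaussian field are quasi-independent when its spectral density lies in a weighted $L^p$ space, for an absolute constant $p<\infty$, is continuous off a closed null set and is bounded below near the origin. For symmetric fields we deduce the box-crossing property for nodal lines. The covariance may change sign and need not be integrable. In particular we treat oscillating covariances that decay more slowly than $|x|^{-3/2}$, the threshold of the Harris criterion. Bogomolny and Schmit predicted that oscillations allow this threshold to be crossed. The main ingredient is a new fact about Bernoulli percolation: on every planar graph with $K$ edges, a connection event has $O(K^{\beta})$ pivotal edges on average, for an absolute constant $\beta<1/2$.
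\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a centered stationary Gaussian field on $\R^2$, with covariance
\[
\kappa(x)=\E[f(0)f(x)]=\int_{\R^2}e^{ik\cdot x}\rho(k)\,dk .
\]
The even function $\rho$ is the \textbf{spectral density}. The components of $\{f=0\}$ and $\{f\ne0\}$ are the \textbf{nodal lines} and \textbf{nodal domains}. We show that crossing events hardly depend on a mildly singular part of $\rho$, and we use this to study nodal percolation. We start with the application.

\paragraph{Box-crossing estimates for oscillating covariances.}
Beffara and Gayet \cite{BG} proved a Russo--Seymour--Welsh (RSW) theorem for nodal lines when $0\le\kappa(x)\le C|x|^{-\alpha}$ with $\alpha=325$. The condition became $\alpha>16$ in \cite{BM}, then $\alpha>4$ in the work of Rivera and Vanneuville \cite{RV}, which is our starting point, and then $\alpha>2$ in \cite{MV}. For nodal domains, though not for nodal lines, positivity and symmetry suffice \cite{KT}. Without positivity, \cite{BG2} treats small discrete perturbations of good models, and \cite{MRV} identifies the critical level as $0$ but gives no box-crossing estimate at that level.

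The Harris criterion, as extended in \cite{W}, predicts that positive correlations of order $|x|^{-\alpha}$ are felt at large scales when $\alpha<3/2$. Bogomolny and Schmit \cite{BS} argued that oscillating correlations escape this criterion. This is their explanation of why the random plane wave, for which $\alpha=1/2$, looks like Bernoulli percolation. Our hypotheses concern $\rho$ rather than $|\kappa|$, and so they take oscillations into account.

\begin{thm}\label{t.rsw}
There is an absolute constant $p_0<\infty$ with the following property. Let $f$ satisfy Condition~\ref{c.spec} below for some $p\ge p_0$, and Condition~\ref{c.sym}. Let $\mathcal Q$ be a quad, that is, a piecewise smooth Jordan domain with two disjoint marked boundary arcs. Then there are $c>0$ and $s_0<\infty$ such that for all $s\ge s_0$,
\[
\Pro\big[\text{a path in }\{f=0\}\cap s\overline{\mathcal Q}\text{ joins the marked arcs of }s\mathcal Q\big]\ge c .
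\]
The same holds for $\{f>0\}$. Almost surely, all nodal lines and nodal domains are bounded.
\end{thm}

A natural family of examples is
\[
\rho_\nu(k)=\frac\nu\pi(1-|k|^2)^{\nu-1}\un_{|k|<1},\qquad
\kappa_\nu(x)=\Gamma(\nu+1)\Big(\frac2{|x|}\Big)^{\nu}J_\nu(|x|),\qquad \nu>0 .
\]
Here $\nu=1$ is the fully band-limited wave, and $\nu\to0$ gives the random plane wave. The function $\kappa_\nu$ oscillates with amplitude $|x|^{-\nu-1/2}$, so $\nu=1$ is exactly the Harris threshold. Since $\rho_\nu\in L^p$ when $(1-\nu)p<1$, we obtain:

\begin{cor}
Theorem~\ref{t.rsw} and Theorem~\ref{t.qi} below apply to $\kappa_\nu$ for all $\nu>1-1/p_0$, that is, for all decay exponents $\alpha>3/2-1/p_0$.
\end{cor}

\paragraph{Conditions on the field.}

\begin{condition}[Depends on $p\in(1,\infty)$]\label{c.spec}
(i) $\|\rho\|_*:=\|(1+|k|)^{14}\rho\|_{L^p}<\infty$. (ii) $\rho$ is continuous outside a closed set of measure zero. (iii) There are $c_0>0$ and a ball $\mathcal B$ centered at $0$ such that $\rho\ge c_0$ on $2\mathcal B$.
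\end{condition}

\begin{condition}[Used only for box-crossing]\label{c.sym}
The law of $f$ is invariant under the symmetries of the square $[-1,1]^2$.
\end{condition}

The weight in (i) makes $f$ almost surely $C^3$. No sign condition and no pointwise decay are imposed on $\kappa$.

\paragraph{The quasi-independence theorem.}
Let $\calE$ be a closed axis-parallel rectangle with sides of length at least $1$. Let $I,J$ be disjoint closed segments of $\partial\calE$, possibly points. The corresponding \textbf{crossing event} is that some path in $\calE\cap\{f>0\}$ joins $I$ to $J$. An \textbf{$n$-crossing event} is a Boolean combination of $n$ crossing events, and its \textbf{support} is the union of their rectangles.

\begin{thm}\label{t.qi}
Let $f$ satisfy Condition~\ref{c.spec} with $p\ge p_0$. For all $n\ge1$ and $\delta>0$ there are $d<\infty$ and $c>0$ such that, for any $n$-crossing events $A$ and $B$:
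\begin{enumerate}
\item if their supports are at distance at least $d$, then $|\Pro[A\cap B]-\Pro[A]\Pro[B]|\le\delta$;
\item if both are increasing and have probability at least $\delta$, then $\Pro[A\cap B]\ge c$.
\end{enumerate}
\end{thm}

The distance $d$ does not depend on the size of the rectangles. By comparison, the bound of \cite{RV} is the supremum of $|\kappa|$ between the supports times, essentially, the product of their areas. Item 2 takes the place of the FKG inequality.

\paragraph{Pivotal edges in planar graphs.}
A \textbf{network} $G$ is a finite planar multigraph with $K$ edges and $m$ distinguished vertices, called terminals. Open each edge independently with probability $1/2$, and let $X$ be the number of open clusters that contain a terminal. An edge is pivotal if changing its state changes $X$. Let $\mathcal I(G)$ be the expected number of pivotal edges.

\begin{thm}\label{t.piv}
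There are absolute constants $\beta<1/2$ and $C<\infty$ such that every network satisfies $\mathcal I(G)\le C\,m^{1-\beta}K^{\beta}$.
\end{thm}

The exponent $1/2$ is classical \cite{AKN,CCFS}. On planar lattices a power saving is known, but it is deduced from RSW estimates \cite{BKS}. We use the implication in the opposite direction. This is possible because Theorem~\ref{t.piv} assumes only planarity.

\paragraph{Limits of the method.}
We do not reach the random plane wave. The constant $p_0$ given by the proof is very large, and we have not computed it. Our argument bounds influences in $\ell^q$ for some $q<2$. The Stein--Tomas inequality suggests that the plane wave would need $q=6/5$, whereas the predicted four-arm exponent allows only $q\ge8/5$. That case seems to require a further idea.

\paragraph{Sketch of the proof.}
To prove Theorem~\ref{t.piv}, we decide the states of all but a fraction $a$ of the edges. We first show that only a fraction $O(a^2)$ of the edges then still matter. Parseval's identity, summed over all dyadic values of $a$, improves this to $o(a^2)$, and iteration turns the gain into a power. Shrinkage under random restrictions is an idea from formula complexity \cite{H}. The related amplification problem for networks is studied in \cite{DZ}.

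Next we let $f$ vary along well separated positive bumps. Each bump typically passes one saddle at a time, so it acts like an edge of a planar network. This gives the $\ell^q$ bound on influences. It follows that a part of the spectrum with small $L^p$ norm, even an unbounded one, carries almost no information about crossing events. After conditioning on this part we are left with a rapidly decorrelating field, for which soft Gaussian arguments suffice.

\paragraph{Outline.}
Section~\ref{s.net} proves Theorem~\ref{t.piv} and Section~\ref{s.qi} proves Theorem~\ref{t.qi}. In Section~\ref{s.rsw} we deduce Theorem~\ref{t.rsw} by Tassion's method \cite{T}. Appendix~\ref{s.app} states the standard results that we use.

\section{Pivotal edges in planar networks: the proof of Theorem~\ref{t.piv}}\label{s.net}

All constants in this section are absolute. Call an edge \textbf{useful} if it lies on a simple path between two distinct terminals. Only useful edges affect $X$.

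For $a\in(0,1]$, independently declare each edge \emph{alive} with probability $a$, and open or closed with probability $(1-a)/2$ each. Contract the open edges and delete the closed ones. This gives a network $G_a$, whose terminals are the images of the old ones. Let $R_a$ be its set of useful edges and $r(a)=\E|R_a|$. Percolation on $G_a$ completes a percolation on $G$, which is independent of the set of alive edges. Hence
\begin{equation}\label{e.restrict}
\mathcal I(G)=a^{-1}\E\,\mathcal I(G_a)\le r(a)/a .
\end{equation}

\begin{lem}\label{l.var}
$\Var X\le 7m$.
\end{lem}
\begin{proof}
Write $X=\sum_V\un\{V\text{ is a cluster}\}$, where $V$ runs over the vertex sets containing a terminal. The terms for $V$ and $V'$ are independent if these sets are disjoint and non-adjacent. For other pairs, bound the covariance by the probability that both sets are clusters. Thus $\Var X$ is at most the expected number of ordered pairs of equal or adjacent terminal clusters. By planarity there are at most $X+6X\le 7m$ such pairs.
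\end{proof}

\begin{lem}\label{l.parseval}
We have $\mathcal I(G)\le2\sqrt{7Km}$. Moreover, if $\mathcal I(G)>0$, then
\[
\mathcal I(G)^2\sum_{i\ge0}\frac{4^{-i}}{r(2^{-i})}\le Cm .
\]
\end{lem}
\begin{proof}
Let $\hat X(S)$ be the Fourier--Walsh coefficients of $X$, and let $W(G)=\sum_e\hat X(\{e\})^2$. Since $X$ is monotone and changes by at most $1$ when an edge is flipped, $\Pro[e\text{ pivotal}]=2|\hat X(\{e\})|$. Cauchy--Schwarz gives $\mathcal I(G)\le2\sqrt{|R_1|\,W(G)}$. With Lemma~\ref{l.var}, this proves the first claim.

Applying the same inequality to $G_a$ and using \eqref{e.restrict}, we get $a^2\mathcal I(G)^2\le4r(a)\,\E W(G_a)$. Averaging over the restriction,
\[
\E W(G_a)=\sum_{S\neq\emptyset}\hat X(S)^2\,|S|\,a(1-a)^{|S|-1}.
\]
The sum of $na(1-a)^{n-1}$ over $a=2^{-i}$ is bounded uniformly in $n$. Therefore $\sum_i\E W(G_{2^{-i}})\le C\Var X$, and the second claim follows.
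\end{proof}

For $\theta>0$ and $\eps_0\in(0,1]$, call $(\theta,\eps_0)$ \textbf{admissible} if
\begin{equation}\label{e.adm}
\mathcal I(G)\le\theta(\eps K+m/\eps)\qquad\text{for all networks and all }\eps\in(0,\eps_0].
\end{equation}
By Lemma~\ref{l.parseval}, $(3,1)$ is admissible. Percolation with a parameter $u\in[1/4,3/4]$ can be sampled by first deleting or contracting each edge with probability $|2u-1|\le1/2$, and then using fair coins. So \eqref{e.adm} holds for these parameters with $2\theta$ in place of $\theta$.

The next lemma uses the exploration martingale of \cite{AKN} together with a ghost field, as in \cite{Hu}. We write $e(V,V')$ for the number of edges between disjoint vertex sets $V$ and $V'$.

\begin{lem}\label{l.parallel}
Let $(\theta,\eps_0)$ be admissible, $t\ge1$, $j\ge t/\eps_0$ and $u\in[1/4,1/2]$. For percolation with parameter $u$ on a planar multigraph with $K$ edges,
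\[
\E\sum_{\{V,V'\}}e(V,V')\un_{e(V,V')\ge j}\le C(\theta t+t^{-2})\frac Kj ,
\]
where the sum is over pairs of distinct clusters.
\end{lem}
\begin{proof}
Let $\vol V$ be the sum of the degrees of the vertices of $V$. A ghost field of intensity $h$ marks each vertex $v$ independently with probability $1-e^{-h\deg v}$. It marks at most $2hK$ vertices on average. Put $k=(j/t)^2$.

First consider pairs in which both clusters have volume at least $k$. Take as terminals a ghost field of intensity $1/k$. With probability at least $(1-e^{-1})^2$ both clusters contain a terminal, and then every edge between them is pivotal. By \eqref{e.adm} with $\eps=t/j$, these pairs contribute at most $C\theta tK/j$.

Now consider pairs whose smaller volume lies in $[D,2D)$, where $D=2^{-i}k>1/2$ and $i\ge1$. Take a ghost field of intensity $1/D$, and let $U$ be the union of the clusters that meet it. With probability at least $e^{-2}(1-e^{-1})$, the larger cluster lies in $U$ and the smaller does not. Let $V_v$ be the cluster of $v$, and put $Y_v=e(V_v,U)$ on the event $\{v\notin U,\ \vol V_v<2D\}$ and $Y_v=0$ otherwise. These pairs contribute at most
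\begin{equation}\label{e.small}
\frac CD\sum_v\deg(v)\,\E[Y_v\un_{Y_v\ge j}].
\end{equation}
Let $M$ be the sum of $u-\un_{e\text{ open}}$ over the edges incident to $V_v$. Let $M'$ be the same sum over those that are not incident to $U$. On the above event, $M-M'=uY_v$. Exploring $V_v$ edge by edge shows that $M$ there equals a martingale with increments bounded by $1$, stopped after at most $2D$ steps. Conditionally on $U$, the edges not incident to $U$ keep their product law, so the same is true of $M'$. Hence $\E Y_v^4\le CD^2$, and \eqref{e.small} is at most $CKD/j^3$. The sum over $D$ is at most $CKk/j^3=CK/(jt^2)$.
\end{proof}

\begin{lem}\label{l.shrink}
If $(\theta,\eps_0)$ is admissible, $t\ge1$ and $a\le\eps_0/(96t)$, then
\[
r(a)\le C(\theta t+t^{-2})a^2K+(4\theta+1)m .
\]
\end{lem}
\begin{proof}
Both sides are additive over components, so assume that $G$ is connected, and fix a planar dual. In this proof, clusters are formed by the open edges of the restriction, and dual clusters by the duals of its closed edges. Call a cluster or a dual cluster \emph{marked} if it is incident to an edge of $R_a$. There are at most $2|R_a|$ of each kind. We claim that every $e\in R_a$ satisfies one of the following.
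\begin{itemize}
\item[(a)] The edge $e$ is pivotal once all alive edges are opened.
\item[(b)] If $e$ is declared closed, it joins two distinct marked clusters of the new restriction.
\item[(c)] If $e$ is declared open, its dual joins two distinct marked dual clusters of the new restriction.
\end{itemize}
If $e$ is a bridge of $G_a$, then (a) holds. Otherwise $e$ lies in a block $H$ of $G_a$ with at least two edges. Call a vertex of $H$ a gate if it can be joined to a terminal without using edges of $H$. Since $e$ is useful, there are at least two gates. Every simple path in $H$ between two gates extends to a simple path between two terminals. We now use Lemma~\ref{l.graph}.

If $H\setminus e$ is a block, it has the same vertices as $H$ and all its edges remain useful, so (b) holds. If both ends of $e$ are gates, then (b) holds again, because every other edge of $H$ lies on a cycle through $e$. In the remaining case, Tutte's theorem shows that $H/e$ is a block. It has two distinct gates, so all its edges remain useful. The edges of $H$ also form a block of the dual restriction, whose vertices are the dual clusters. Hence the two dual clusters incident to $e$ are distinct, and each is incident to another edge of $H$. This gives (c).

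Each of the three properties depends only on the edges other than $e$. By \eqref{e.adm} with $\eps=a$, the expected number of alive edges satisfying (a) is at most $2\theta(a^2K+m)$. For (b), it is $2a/(1-a)\le4a$ times the expected number of closed edges between distinct marked clusters. By planarity, at most $6|R_a|$ pairs of marked clusters are adjacent. Lemma~\ref{l.parallel} with $j=1/(96a)$ therefore bounds the contribution of (b) by
\[
4a\big(6j\,r(a)+C(\theta t+t^{-2})K/j\big)=\tfrac14r(a)+C'(\theta t+t^{-2})a^2K .
\]
The same argument in the dual graph applies to (c). Adding the three bounds and moving $r(a)/2$ to the left proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.piv}]
Lemma~\ref{l.shrink} with $(\theta,\eps_0)=(3,1)$ and $t=1$ gives $r(a)\le C(a^2K+m)$ for $a\le1/96$. For larger $a$ this bound is trivial. Inserting it in Lemma~\ref{l.parseval}, for the indices with $4^i\le K/m$, gives
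\[
\mathcal I(G)^2\le\frac{CKm}{\log(K/m)}\qquad(K\ge2m>0).
\]
It follows that every $\theta>0$ is admissible with some $\eps_0$. Indeed, for a large $N=N(\theta)$, we have $\mathcal I(G)\le2\theta\sqrt{Km}$ when $K\ge Nm$. When $K<Nm$, we have $\mathcal I(G)\le Nm\le\theta m/\eps$ for $\eps\le\theta/N$.

Apply Lemma~\ref{l.shrink} again, choosing first $t$ large and then $\theta$ small. We obtain an absolute constant $a\in(0,1/2)$ such that every network satisfies
\[
r(a)\le\tfrac12a^2K+2m .
\]
An $a^{n+1}$-restriction is an $a$-restriction of an $a^n$-restriction. A simple path between terminals after the second step lifts to one before it, so it stays within the subnetwork $R_{a^n}$. Applying the last bound to this subnetwork gives $r(a^{n+1})\le\frac12a^2r(a^n)+2m$. Hence $r(a^n)\le(a^2/2)^nK+4m$.

We may assume $K>m>0$. Let $n$ be the least integer with $(a^2/2)^nK\le m$. Then \eqref{e.restrict} gives
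\[
\mathcal I(G)\le5ma^{-n}\le5a^{-1}m(K/m)^\beta,\qquad\beta=\frac{\log(1/a)}{\log(2/a^2)}<\frac12 .\qedhere
\]
\end{proof}

\section{From networks to Gaussian fields: the proof of Theorem~\ref{t.qi}}\label{s.qi}

Throughout this section $f$ satisfies Condition~\ref{c.spec}. Multiplicative constants may depend on $\rho$ and $p$, but all exponents are absolute. Events are viewed as sets of continuous functions. We write $H_b$ for the Cameron--Martin space of a field $b$.

\subsection{Influences}

A \textbf{noise} is a centered stationary Gaussian field whose spectral density lies between $c_0\un_{\mathcal B}$ and $\rho$. Fix a Schwartz function $\varphi\ge0$ that is positive on $[-1,1]^2$ and has Fourier support in $\mathcal B$. For $z\in\Z^2$, put $\varphi_z=\varphi(\cdot-z)$. We have $\|\sum a_z\varphi_z\|_{L^2}\le C\|a\|_{\ell^2}$. By duality, after multiplying $\varphi$ by a small constant, every finite signed measure $\mu$ satisfies
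\begin{equation}\label{e.bessel}
\sum_z\Big(\int\varphi_z\,d\mu\Big)^2\le\frac{c_0}2\int_{\mathcal B}|\hat\mu(k)|^2dk .
\end{equation}
Thus every noise $b$ satisfies $\|\sum a_z\varphi_z\|_{H_b}\le\|a\|_{\ell^2}$. It can also be realized as an independent sum
\begin{equation}\label{e.dec}
b=b_1+b_2+\sum_z\xi_z\varphi_z ,
\end{equation}
where $b_1$ is stationary with density $\frac{c_0}2\un_{\mathcal B}$, $b_2$ is Gaussian, and the $\xi_z$ are standard Gaussian variables.

For a function $h$, put $h_z=\sup_{z+[0,1]^2}|h|$. Then
\begin{equation}\label{e.dom}
|h|\le h^+:=C\sum_zh_z\varphi_z,\qquad \sum_zh_z^2\le C\|h\|^2_{W^{2,2}(\R^2)},
\end{equation}
where the second inequality is the Sobolev embedding.

Given an increasing event $A$, a noise $b$ and a deterministic $u\in C^3(\R^2)$, define the \textbf{influence}
\[
m_z(u)=\frac d{d\eps}\Big|_{\eps=0}\Pro[b+u+\eps\varphi_z\in A]=\E[\xi_z\un_A(b+u)]\ge0 .
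\]
Bessel's inequality gives
\begin{equation}\label{e.l2}
\sum_zm_z(u)^2\le1 .
\end{equation}
We improve the exponent $2$ at the places where $u$ is not too large. Let
\[
Z_z(u)=\sup_{x\in\R^2}\max_{|\gamma|\le3}\frac{|\partial^\gamma u(x)|}{1+|x-z|}.
\]

\begin{prop}\label{p.lq}
There are absolute constants $q\in(1,2)$ and $a_0<\infty$ such that, for every crossing event, every noise, every $u$ and every $\lambda\ge1$,
\[
\Big(\sum_{z:\,Z_z(u)\le\lambda}m_z(u)^q\Big)^{1/q}\le C\lambda^{a_0}.
\]
\end{prop}

The influence of an intersection of increasing events is at most the sum of their influences. So the bound holds, with an extra factor $n$, for intersections of $n$ crossing events.

\subsection{Bumps act as edges: the proof of Proposition~\ref{p.lq}}

Let $A$ be the crossing event of $(\calE,I,J)$. Let $S\subset\{z:Z_z(u)\le\lambda\}$ have cardinality $s$. It suffices to prove
\begin{equation}\label{e.weak}
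\sum_{z\in S}m_z(u)\le C\lambda^{a_0}s^{1/2-c_1}
\end{equation}
for an absolute $c_1>0$. Indeed, the $s$-th largest of these influences is then at most $C\lambda^{a_0}s^{-1/2-c_1}$.

Put
\[
\delta=s^{-(1/2-\beta)/2},\qquad L=\lceil s^\eta\rceil,\qquad T=\log s,
\]
where $\eta>0$ is a small absolute constant chosen at the end. If $s$ is bounded or $\lambda>L$, then \eqref{e.weak} follows from \eqref{e.l2}, with $a_0=c_1/\eta$. So assume that $s$ is large and $\lambda\le L$. Split $S$ into its $9L^2$ classes modulo $3L\Z^2$, and fix one class $S'$. The discs $D_z=B(z,L+1)$, $z\in S'$, are disjoint.

\medskip\noindent\emph{Step 1: truncating the bumps.}
Let $\tilde\varphi=\varphi\,\chi(\cdot/L)$, where $0\le\chi\le1$ is smooth, supported in $B(0,1)$ and equal to $1$ on $B(0,1/2)$. Define
\[
\psi=u+b_1+b_2+\sum_{z\notin S'}\xi_z\varphi_z,\qquad
P(\eps)=\Pro\Big[\psi+\sum_{z\in S'}(\xi_z+\eps)\varphi_z\in A\Big].
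\]
Define $\tilde P$ in the same way, with $\tilde\varphi_z$ in the last sum.

Since $\varphi$ is Schwartz, $0\le(\varphi-\tilde\varphi)(x)\le Cs^{-5}(1+|x|)^{-3}$. If $\eps\in[0,1]$ and $\max_{S'}|\xi_z|\le s$, the two fields therefore differ by at most $\sum a_y\varphi_y$, for a deterministic sequence with $\|a\|_{\ell^2}\le Cs^{-3}$. Shifting $(\xi_y)$ by $\pm a$ changes probabilities by at most $\|a\|_{\ell^2}$. By monotonicity, $|P-\tilde P|\le Cs^{-3}$ on $[0,1]$. Differentiating the Gaussian density gives $|P''|\le2s$. Comparing difference quotients on $[0,1/s]$, we get
\begin{equation}\label{e.trunc}
\sum_{z\in S'}m_z(u)=P'(0)\le C+\sup_{\eps\in[0,1]}\tilde P'(\eps).
\end{equation}

\medskip\noindent\emph{Step 2: most bumps meet one singularity at a time.}
Fix $z\in S'$ and let $F_t=\psi+t\tilde\varphi_z$. A pair $(t,x)$ with $|t|\le T+1$ and $x\in D_z\cap\calE$ is \emph{singular} if $F_t(x)=0$ and one of the following holds:
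\begin{itemize}
\item $\nabla F_t(x)=0$ (type $j=2$);
\item $x$ lies on a side of $\calE$, and the derivative of $F_t$ along that side vanishes at $x$ (type $j=1$).
\end{itemize}
We then call $t$ a \emph{threshold} of $z$. For type $1$, gradients and Hessians are taken along the side. Call $z$ \textbf{generic} if:
\begin{itemize}
\item $D_z$ contains no corner of $\calE$ and no endpoint of $I$ or $J$;
\item at each singular pair the Hessian is invertible and $\tilde\varphi_z(x)>0$, and no pair of type $2$ has $x\in\partial\calE$;
\item distinct singular pairs satisfy $|t-t'|>2\delta$.
\end{itemize}
Genericity depends only on $\psi$. The first requirement fails for at most $8$ sites.

\begin{lem}\label{l.generic}
Each of the other sites is generic with probability at least $1-CL^{C}\delta^{1/40}$.
\end{lem}
\begin{proof}
Put $\alpha=\delta^{1/40}$ and $d=\alpha^2$. By Lemma~\ref{l.tail}, outside an event of probability $CL^2e^{-cL^2}$, all the $F_t$ have $C^3$ norm at most $M=CL^2$ on a unit neighborhood of $D_z$. We work under this bound. We may assume that $M\alpha$ is small, since otherwise there is nothing to prove.

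We bound densities by conditioning on $\psi-b_1$. The $2$-jet of $b_1$ at a point is non-degenerate. The covariance of its $1$-jets at two points at distance $\ell$ has eigenvalues at least $c\min(1,\ell)^6$. For $\ell\ge1$ this follows from non-degeneracy, compactness and decay of correlations. For $\ell\le1$ it follows from Hermite interpolation: any pair of $1$-jets of norm $1$ is realized by a cubic polynomial times a translate of $\varphi$, with Cameron--Martin norm $O(\ell^{-3})$.

We now exclude three events by passing to nets.

\emph{Some singular pair has a Hessian eigenvalue of modulus at most $\alpha$.} An $\alpha$-net in $(t,x)$ has at most $CL^C\alpha^{-1-j}$ points. At one of them the value, the gradient and an eigenvalue are all $O(M\alpha)$. At a given point this has probability at most $CL^C\alpha^{j+2}$. The total is $CL^C\alpha$.

\emph{Two singular pairs, of types $j$ and $j'$, satisfy $|t-t'|\le2\delta$ and $|x-x'|\ge d$.} A $\delta$-net in $(t,x,x')$ gives the bound
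\[
CL^C\delta^{-1-j-j'}\cdot\delta^{2+j+j'}d^{-18}\le CL^C\alpha .
\]

\emph{A pair of type $2$ lies within distance $d$ of $\partial\calE$.} A $d$-net in $t$ and along the sides gives the bound $CL^Cd^{-2}d^3$.

The same net argument shows that, almost surely, $\psi$ itself has no singular zero. If $\tilde\varphi_z(x)=0$, then $\nabla\tilde\varphi_z(x)=0$ as well. So almost surely $\tilde\varphi_z(x)>0$ at every singular pair.

Outside these events, two singular pairs with $|t-t'|\le2\delta$ satisfy $|x-x'|<d$. They have the same type and, for type $1$, lie on the same side. Since $d$ and $\delta/\alpha$ are much smaller than $\alpha/M$, the implicit function theorem puts them on a single branch $x(\cdot)$ of critical points. The critical value has derivative $\tilde\varphi_z(x(t))\ge0$, and this derivative is positive wherever the value vanishes. So the value vanishes only once, and the two pairs coincide.
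\end{proof}

Consider the set $\mathcal P=(\{F>0\}\cap\calE)\cup I\cup J$, where $F=\psi+\sum_{S'}t_z\tilde\varphi_z$. Almost surely, $A$ holds exactly when $I$ and $J$ lie in the same component of $\mathcal P$.

Let $z$ be generic. As $t_z$ moves in an interval free of thresholds, $\mathcal P$ changes by an isotopy of $\calE$ supported in $D_z$. When $t_z$ increases through a threshold, the Morse lemma leaves three possibilities:
\begin{itemize}
\item a small disc or half-disc appears;
\item a small hole is filled;
\item one contact is created, either between two local pieces of $\{F>0\}$ or between one piece and a side.
\end{itemize}
For connectivity, the effect is therefore either nothing or the addition of one arc in $D_z$, with its ends in $\mathcal P$ and its interior disjoint from $\mathcal P$.

\medskip\noindent\emph{Step 3: the network.}
Fix $\eps\in[0,1]$ and condition on $\psi$. The variables $t_z=\xi_z+\eps$, $z\in S'$, are independent. Given the others, $A$ holds exactly when $t_z>\tau_z$, for some $\tau_z\in[-\infty,\infty]$. Let $\gamma$ be the standard Gaussian density. Then
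\[
\tilde P'(\eps)=\E\sum_{z\in S'}\tilde m_z,\qquad
\tilde m_z=\E[\xi_z\un_A(F)\mid\psi]=\E[\gamma(\tau_z-\eps)\mid\psi].
\]
Since $\sum\tilde m_z^2\le1$, Cauchy--Schwarz and Lemma~\ref{l.generic} show that the non-generic sites contribute at most $(8+CsL^C\delta^{1/40})^{1/2}$. The events $|\tau_z|>T$ contribute at most $s\gamma(T-1)\le1$. In the remaining case, $z$ is generic and $\tau_z$ is one of its thresholds.

For each threshold $\tau\in[-T,T]$ of a generic site, choose an interval $W_{z,\tau}\subset(\tau-\delta,\tau+\delta)$ that has mass $\frac12\delta\gamma(\tau-\eps)$ on each side of $\tau$ under the law of $t_z$. This is possible because $\delta T$ is small. The intervals belonging to one site are disjoint.

If $t_z$ lies in such an interval, reveal only the interval. Otherwise reveal $t_z$. Each unrevealed variable lies above or below its threshold according to an independent fair coin. Place all these variables just below their thresholds, and form a graph whose vertices are the components of $\mathcal P$ and whose edges are the arcs from Step 2. The arcs lie in disjoint discs, so this graph is planar. It has at most $s$ edges. Take as terminals the components of $I$ and $J$. Then $A$ is the event that the terminals are connected in percolation with parameter $1/2$.

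On $\{t_z\in W_{z,\tau}\}$, the site $z$ gives a pivotal edge exactly when $\tau_z=\tau$. Since $\tau_z$ does not depend on $t_z$, Theorem~\ref{t.piv} yields
\[
\sum_{z\text{ generic}}\ \sum_{\tau\in[-T,T]}\delta\gamma(\tau-\eps)\,\Pro[\tau_z=\tau\mid\psi]\le Cs^\beta .
\]
Combining the three contributions with \eqref{e.trunc}, and summing over the classes, we get
\[
\sum_{z\in S}m_z(u)\le CL^C\big(\delta^{-1}s^\beta+s^{1/2}\delta^{1/80}\big)\le CL^Cs^{1/2}\delta^{1/80}.
\]
For $\eta$ small enough this proves \eqref{e.weak}.\qed

\subsection{Crossing events forget a small part of the spectrum}

\begin{prop}\label{p.forget}
There are absolute constants $p_0<\infty$ and $\vartheta>0$ such that the following holds for $p\ge p_0$. Suppose $f=b+g$, where $b$ is a noise and $g$ is an independent stationary Gaussian field with density $\rho_g$ and $\|\rho_g\|_*\le\eps\le1$. Then every $n$-crossing event $A$ satisfies
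\[
\Var\big(\Pro[A\mid g]\big)\le C_n\eps^{\vartheta}.
\]
The constant $C_n$ does not depend on the decomposition.
\end{prop}
\begin{proof}
The indicator of $A$ is a linear combination of indicators of intersections of crossing events, with coefficients bounded in terms of $n$. So assume that $A$ is such an intersection.

For $t\in(0,1)$, split $g$ into independent parts $g_t$ and $g-g_t$, with densities $t\rho_g$ and $(1-t)\rho_g$. Put $U_t(u)=\Pro[b+(g-g_t)+u\in A]$. By \eqref{e.cov},
\[
\Var\big(\Pro[A\mid g]\big)=\int_0^1\E\|\nabla U_t(g_t)\|_{H_g}^2\,dt .
\]
Let $m_z^t=\E[m_z(g)\mid g_t]$. This is the influence for the noise $b+g-g_t$ and the background $g_t$, so Proposition~\ref{p.lq} applies to it. By monotonicity and \eqref{e.dom},
\[
|\langle\nabla U_t(g_t),h\rangle|\le C\sum_zm_z^th_z\qquad(h\in H_g).
\]

We decompose $h$ according to the size of $w=(1+|k|)^{14}\rho_g$. Let $E_0=\{w<2\}$ and $E_j=\{2^j\le w<2^{j+1}\}$ for $j\ge1$. The inequalities of H\"older and Markov give
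\[
\int(1+|k|)^{10}\rho_g\le C\eps,\qquad v_j:=\int_{E_j}\rho_g\le C\eps\,2^{-j(p-1)}.
\]
Write $h=\int e^{ik\cdot x}\zeta(k)\rho_g(k)\,dk$, so that $\|h\|_{H_g}^2=\int|\zeta|^2\rho_g$. Restricting $\zeta$ to the sets $E_j$ gives an orthogonal decomposition $h=\sum_jh^j$. By \eqref{e.dom}, Plancherel and Cauchy--Schwarz,
\[
\|(h^j_z)\|_{\ell^2}\le C2^{j/2}\|h^j\|_{H_g},\qquad\|(h^j_z)\|_{\ell^\infty}\le v_j^{1/2}\|h^j\|_{H_g}.
\]
Let $q'>2$ be conjugate to $q$, and set $\vartheta=1-2/q'$. Interpolation gives
\[
\|(h^j_z)\|_{\ell^{q'}}\le C2^{j/2}v_j^{\vartheta/2}\|h^j\|_{H_g}.
\]
In $\sum_zm^t_zh_z^j$, use Proposition~\ref{p.lq} for the sites with $Z_z(g_t)\le2^j$, and Cauchy--Schwarz for the others. Taking the supremum over $h$, we obtain
\begin{equation}\label{e.grad}
\|\nabla U_t(g_t)\|^2_{H_g}\le C_n\sum_{j\ge0}2^j\Big(2^{2a_0j}v_j^\vartheta+\sum_z(m_z^t)^2\un_{Z_z(g_t)>2^j}\Big).
\end{equation}
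Set $p_0=1+(2a_0+2)/\vartheta$. The first terms in \eqref{e.grad} then sum to at most $C_n\eps^\vartheta$.

For the second terms, Lemma~\ref{l.tail} and a union bound over unit squares give
\[
\pi_j:=\sup_t\Pro[Z_z(g_t)>2^j]\le C\exp(-c4^j/\eps).
\]
H\"older's inequality and hypercontractivity \eqref{e.hyper} yield
\[
\E\big[(m^t_z)^2\un_{Z_z(g_t)>2^j}\big]\le\|m_z^t\|^2_{L^{1+1/t}}\,\pi_j^{(1-t)/(1+t)}\le\E[m_z(g)^2]\,\pi_j^{(1-t)/2}.
\]
Sum over $z$ using \eqref{e.l2}, and note that $\int_0^1\pi_j^{(1-t)/2}dt\le C\eps4^{-j}$. The second terms therefore contribute at most $C_n\eps\sum_j2^{-j}$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.qi}}

Fix $\eps\in(0,1]$. Choose an even $\chi_0\in C_c^\infty$ with $c_0\un_{\mathcal B}\le\chi_0^2\le c_0\un_{2\mathcal B}$. The function $(\rho-\chi_0^2)^{1/2}$ is continuous on an open set of full measure. It is therefore an almost everywhere limit from below of even non-negative functions in $C_c^\infty$. By dominated convergence, one of them, $\chi_1$, satisfies $\|\rho-\chi_0^2-\chi_1^2\|_*\le\eps$.

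Write $f=b+g$, where the noise $b$ has density $\chi_0^2+\chi_1^2$ and $g$ is independent of $b$. The covariance $\kappa_b$ is a Schwartz function. The two estimates for $b$ below are soft, and they hold for every value of $g$.

\begin{proof}[Proof of Item 1]
By linearity, assume that $A$ and $B$ are intersections of crossing events. Condition on $g$ and apply \eqref{e.cov} to the field $b$. Let $\nabla^A_t,\nabla^B_t\in H_b$ be the gradients in that formula.

The functional $h\mapsto\langle\nabla_t^A,h\rangle$ is non-negative whenever $h\ge0$ on the support of $A$, and $H_b$ contains a function that is positive on this support. By the Riesz extension theorem, $\nabla_t^A=\kappa_b*\mu^A_t$ for a positive measure $\mu_t^A$ on the support. By \eqref{e.bessel},
\[
\sum_z\mu_t^A(z+[0,1]^2)^2\le C\|\nabla^A_t\|_{H_b}^2 .
\]
The same holds for $B$. Young's inequality now gives
\[
|\langle\nabla_t^A,\nabla_t^B\rangle|=\Big|\iint\kappa_b(x-y)\,d\mu_t^A(x)\,d\mu_t^B(y)\Big|\le C\omega_b(d)\,\|\nabla_t^A\|_{H_b}\|\nabla_t^B\|_{H_b},
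\]
where $\omega_b(d)=\sum_{|z|\ge d-2}\sup_{z+[-1,1]^2}|\kappa_b|$. Formula \eqref{e.cov} also shows that $\int_0^1\E[\|\nabla_t^A\|_{H_b}^2\mid g]\,dt\le1$, and likewise for $B$. Hence $|\Cov(\un_A,\un_B\mid g)|\le C\omega_b(d)$. With Proposition~\ref{p.forget},
\[
|\Cov(\un_A,\un_B)|\le C\omega_b(d)+C_n\eps^\vartheta .
\]
Choose first $\eps$ small and then $d$ large.
\end{proof}

\begin{proof}[Proof of Item 2]
By Proposition~\ref{p.forget} and Chebyshev's inequality, we can choose $\eps=\eps(n,\delta)$ so that, with probability at least $1/2$, both $\Pro[A\mid g]$ and $\Pro[B\mid g]$ are at least $\delta/2$. Fix such a $g$.

The density of $b$ is bounded and compactly supported, so \eqref{e.dom} gives $\|h^+\|_{H_b}\le C_b\|h\|_{H_b}$ for some $C_b\ge1$. For $\Lambda>0$, let $\Phi_A=\Lambda\un\{\cdot+g\notin A\}$, and define $\Phi_B$ similarly.

Take any two controls $v^A,v^B$ in the variational formula \eqref{e.bd}. The control $v=(v^A)^++(v^B)^+$ is adapted and dominates both of them pointwise. It satisfies $\|v\|^2\le2C_b^2(\|v^A\|^2+\|v^B\|^2)$. Since $\Phi_A$ and $\Phi_B$ are decreasing and non-negative, \eqref{e.bd} yields
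\[
-\log\E e^{-\Phi_A(b)-\Phi_B(b)}\le2C_b^2\big(-\log\E e^{-\Phi_A(b)}-\log\E e^{-\Phi_B(b)}\big).
\]
Letting $\Lambda\to\infty$ gives $\Pro[A\cap B\mid g]\ge(\delta/2)^{4C_b^2}$. Averaging over $g$ concludes the proof.
\end{proof}

\section{Box-crossing by Tassion's method: the proof of Theorem~\ref{t.rsw}}\label{s.rsw}

The geometric constructions in this section are due to Tassion \cite{T}. We include them to check that Theorem~\ref{t.qi} can replace both FKG and independence. Each use of Item 2, which we call \emph{gluing}, involves a bounded number of crossing events. All scales are at least $2$.

Let $\Cross(a,s)$ be the left-right crossing of $[0,a]\times[0,s]$. Let $\Circ(s)$ be the event that the four $4s\times s$ rectangles making up $[-2s,2s]^2\setminus(-s,s)^2$ are crossed lengthwise. This event produces a positive circuit in the annulus. Duality and symmetry give $\Pro[\Cross(s,s)]=1/2$. By gluing overlapping rectangles and squares, a lower bound on $\Pro[\Cross(4s/3,s)]$ gives lower bounds on $\Pro[\Circ(s)]$ and on $\Pro[\Cross(Ns,s)]$ for each fixed $N$.

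\medskip\noindent\emph{Step 1: landing points.}
Let $\mathcal H_s(\alpha,\alpha')$ be the crossing of $[-s/2,s/2]^2$ from its left side to $\{s/2\}\times[\alpha,\alpha']$. The function
\[
\phi_s(\alpha)=\Pro[\mathcal H_s(0,\alpha)]-\Pro[\mathcal H_s(\alpha,s/2)]
\]
is non-decreasing and satisfies $\phi_s(0)\le0$. It is continuous because $f$ almost surely does not vanish at a given point. Let $\alpha_s>0$ be the largest $\alpha\le s/4$ with $\phi_s(\alpha)\le1/8$. Since $\Pro[\mathcal H_s(0,s/2)]\ge1/4$, we have $\Pro[\mathcal H_s(\alpha_s,s/2)]\ge1/16$. Moreover,
\begin{equation}\label{e.P2}
\Pro[\mathcal H_s(0,\alpha)\setminus\mathcal H_s(\alpha,s/2)]\ge1/8\qquad\text{if }\alpha_s<s/4\text{ and }\alpha_s\le\alpha\le s/2 .
\end{equation}
Let $\mathcal X_s$ be the intersection of the four reflections of $\mathcal H_s(\alpha_s,s/2)$ with a vertical crossing of the square. By gluing, $\Pro[\mathcal X_s]\ge c$. On this event, one positive component of the square meets each vertical side both above height $\alpha_s$ and below height $-\alpha_s$.

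\medskip\noindent\emph{Step 2: good scales.}
Call $s\ge3$ \emph{good} if $\alpha_s\le2\alpha_{2s/3}$. We claim that good scales satisfy $\Pro[\Cross(4s/3,s)]\ge c$.

If $\alpha_s=s/4$, glue five translates of $\mathcal X_s$, spaced vertically by $s/4$. Each contains an arc with both ends on the left side. Consecutive arcs have interlaced endpoints, so they meet. Together they cross a rectangle of width $s$ and height $3s/2$ vertically.

Otherwise put $\alpha=\alpha_{2s/3}$. Glue $\mathcal X_{2s/3}$, the translate of $\mathcal H_s(0,2\alpha)$ by $(-s/6,-\alpha)$, and the mirror image of this translate in the vertical axis. The last two events have probability at least $1/8$ by \eqref{e.P2}. Their paths end on $\{\pm s/3\}\times[-\alpha,\alpha]$, so both meet the component given by $\mathcal X_{2s/3}$. This crosses a $4s/3\times s$ rectangle.

\medskip\noindent\emph{Step 3: growth of $\alpha_t$.}
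We show that there is $C_1$ such that, for every large good $s$, some $t\in[8s,C_1s]$ satisfies $\alpha_t>s$.

Suppose that $t\ge8s$ and $\alpha_t\le s$. Glue $\mathcal H_t(0,s)$, its mirror image across the right side of the square, and $\Circ(s)$ centered at $(t/2,0)$. This gives $\Pro[\Cross(2t,t)]\ge c$. Hence $\Pro[\Circ(t)]\ge c_2$, with $c_2$ independent of $s$ and $t$.

Choose $k$ with $(1-c_2)^k<1/16$, and let $C_1=8^{k+1}$. Suppose that $\alpha_t\le s$ throughout $[8s,C_1s]$. For large $s$, Item 1 of Theorem~\ref{t.qi} shows that at least one of the events $\Circ(8^is)$, $1\le i\le k$, occurs with probability greater than $7/8$. Take $t=C_1s$ and center these annuli at $(t/2,0)$. If one of the circuits is present, then $\mathcal H_t(0,s)$ implies $\mathcal H_t(s,t/2)$. This contradicts \eqref{e.P2}.

\medskip\noindent\emph{Step 4: all scales.}
If none of the scales $(3/2)^it$, $1\le i\le N$, is good, then $2^N\alpha_t\le(3/2)^Nt/4$. Since $\alpha_t>0$, there are arbitrarily large good scales. Applied to the $t$ of Step 3, the same inequality shows that every large good $s$ is followed by a good scale in $[8s,Cs]$. So every large $s$ has a good scale in $[s/C,s]$. By Step 2 and gluing, $\Pro[\Cross(2s,s)]\ge c$ for all large $s$.

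\medskip\noindent\emph{Step 5: conclusion.}
Choose two finite chains of rectangles, at positive distance from each other, such that crossing all the rectangles of either chain lengthwise forces a crossing of $\mathcal Q$. Let $A_s$ be the event that the first chain, dilated by $s$, is crossed in $\{f>0\}$. Let $B_s$ be the event that the second is crossed in $\{f<0\}$. By duality, both are almost surely equal to $n$-crossing events, with $n$ depending only on $\mathcal Q$.

Gluing and the symmetry $f\mapsto-f$ give $\Pro[A_s],\Pro[B_s]\ge c$. Item 1 then gives $\Pro[A_s\cap B_s]\ge c^2/2$ for large $s$. On this event, a nodal line crosses $s\mathcal Q$ between the positive and the negative path.

Finally, Item 1 shows that for each $k$, the probability that none of $\Circ(8s),\dots,\Circ(8^ks)$ occurs is at most $(1-c)^k+o(1)$ as $s\to\infty$. So almost surely every ball is surrounded by a positive circuit and, by symmetry, by a negative one. Hence all nodal lines and nodal domains are bounded.\qed

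\appendix
\section{Standard tools}\label{s.app}

\paragraph{Gaussian identities.}
Let $(Y_t)_{t\in[0,1]}$ be a Brownian motion in a separable Hilbert space, and let $H$ be the Cameron--Martin space of $Y=Y_1$. In our applications the ambient space is $W^{2,2}$ of a large ball. For bounded measurable $F$, put $F_t(u)=\E F(u+Y-Y_t)$. For $t<1$ this function is smooth along $H$, and the chaos expansion gives
\begin{equation}\label{e.cov}
\Cov(F(Y),G(Y))=\int_0^1\E\langle\nabla F_t(Y_t),\nabla G_t(Y_t)\rangle_H\,dt .
\end{equation}
Nelson's hypercontractive inequality states that
\begin{equation}\label{e.hyper}
\|F_t(Y_t)\|_{L^{1+1/t}}\le\|F(Y)\|_{L^2}.
\end{equation}
See \cite{J} for both tools. The Bou\'e--Dupuis formula, in the form proved in \cite{BD}, is
\begin{equation}\label{e.bd}
-\log\E e^{-F(Y)}=\inf_v\E\Big[F\Big(Y+\int_0^1v_t\,dt\Big)+\frac12\int_0^1\|v_t\|_H^2\,dt\Big],
\end{equation}
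where $v$ runs over predictable square-integrable $H$-valued processes.

\paragraph{Regularity.}
The next lemma follows from the embedding $W^{5,2}\subset C^3$ and Gaussian concentration.

\begin{lem}\label{l.tail}
Suppose that all derivatives of order at most $5$ of a centered planar Gaussian field have variance at most $\sigma^2$. Then its $C^3$ norm on a unit square exceeds $\lambda$ with probability at most $Ce^{-c\lambda^2/\sigma^2}$, with absolute constants.
\end{lem}

By Bulinskaya's lemma, $\{f=0\}$ is almost surely a regular curve that is transverse to any given segment. Consequently, almost surely, a rectangle has a positive left-right crossing if and only if it has no negative top-bottom crossing. See \cite[Appendix A]{RV}.

\paragraph{Blocks.}
A block is a multigraph without isolated vertices in which any two distinct edges lie on a common cycle. The blocks of a graph are its maximal subgraphs of this kind. The following facts can be found in \cite{O}.

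\begin{lem}\label{l.graph}
(i) In a loopless block, every edge lies on a simple path between any two given distinct vertices. (ii) (Tutte) If $e$ is an edge of a block $H$ with at least two edges, then $H\setminus e$ or $H/e$ is a block. (iii) Planar duality exchanges deletion and contraction, and the resulting minors have the same partition of their edges into blocks.
\end{lem}

\end{document}
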